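# A converse to Garland's method and the threshold for property (T) in random simplicial complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fundamental group of a finite 2-complex has Kazhdan's property (T) if the second eigenvalue of every link is less than $1/2$. We prove converses to this criterion. If the links have large girth and every edge lies in at most 14 triangles, then the group has the Haagerup property, and 14 is best possible. For complexes with distance-regular links, including many hyperbolic buildings, the spectral criterion is necessary as well as sufficient. For random Steiner complexes of degree $k$ built from spread triple systems, we find the exact threshold: with high probability the group has the Haagerup property if $k\le14$ and property (T) if $k\ge15$. The fundamental group of the Linial–Meshulam complex has the Haagerup property whenever $np\le10$.

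**Keywords:** random simplicial complexes, spectral gap, property (T), Haagerup property

## 1 Introduction

The Linial–Meshulam complex $Y(n,p;2)$ has vertex set $[n]$ and all possible edges, and contains each triangle independently with probability $p$. Its first cohomology vanishes at $np=2\log n$ [22]. Above this threshold, Fountoulakis and Przykucki [14] showed that the spectral gap of its Laplace operator is asymptotic to the minimum co-degree. Their lower bound comes from Garland's method [16], which deduces the expansion of a complex from that of its links.

Garland's method works with coefficients in any unitary representation, so it also yields property (T). When the degrees grow, its hypothesis holds with room to spare. When they are bounded, the hypothesis fails below a certain degree, and one would like to know whether property (T) fails with it. We show that in several basic settings it does, at exactly the same point.

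We write *w.h.p.* for "with probability tending to 1 as $n\to\infty$".

### 1.1 The spectral gap of the links and property (T)

A group has *property (T)* if each of its continuous isometric actions on a Hilbert space has a fixed point. A countable group has the *Haagerup property* if it has a metrically proper isometric action on a Hilbert space. In that case it has no infinite subgroup with property (T).

Let $L_v$ be the link graph of a vertex $v$, and let $\lambda(L_v)$ be the second largest eigenvalue of its random walk. The *degree* of an edge is the number of triangles containing it. The following is due to Żuk [28] and to Ballmann and Świątkowski [3]. It remains valid when triangles carry multiplicities [19].

**Theorem 1.** *Let $\Gamma$ act properly and cocompactly on a simply connected pure 2-complex. If every link is connected and satisfies $\lambda(L_v)<1/2$, then $\Gamma$ has property (T).*

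There is a refinement for complexes whose vertices are properly coloured with three types. Suppose that $\lambda(L_v)=\cos\alpha_i$ for every $v$ of type $i$. Then a closed, type-preserving, triangle-transitive group of automorphisms has property (T) if
$$\alpha_1+\alpha_2+\alpha_3>\pi. \tag{1}$$
This is due to Ershov and Jaikin-Zapirain [13, Theorem 5.9], following Dymara and Januszkiewicz [12]; see [8, Section 2] for this formulation.

### 1.2 Converses to the spectral criterion

By the Alon–Boppana bound, a $k$-regular graph of large girth has $\lambda\ge2\sqrt{k-1}/k-o(1)$. Hence Theorem 1 cannot apply to such links when $k\le14$. Our first result shows that the conclusion then fails in the strongest sense.

**Theorem 2.** *There is a constant $g_0$ such that the following holds. Let $\Gamma$ act properly and cocompactly on a simply connected 2-complex. If every link has girth at least $g_0$ and every edge has degree at most 14, then $\Gamma$ has the Haagerup property.*

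*With 15 in place of 14 the statement is false for every $g_0$.*

Lubotzky, Manning and Wilton [25] constructed generalised triangle groups with property (T) in every degree $k\ge18$. Caprace, Conder, Kaluba and Witzel [8] reached $k=5$ with links of small girth. In the opposite direction, the closest earlier result is Ashcroft's link condition for the Haagerup property [2], which builds walls from separated cutsets in the links. Theorem 2 asks for no cutsets, and its links may be Ramanujan graphs.

For sufficiently regular links, large girth is not needed.

**Theorem 3.** *Let $X$ be a simply connected 2-complex whose vertices are properly coloured with three types. Suppose that every link is either the incidence graph of a finite projective plane, or a finite distance-regular graph of degree at least 2 and girth at least 8. Suppose also that $\lambda(L_v)=\cos\alpha_i$ for every $v$ of type $i$, where the $\alpha_i$ satisfy the triangle inequalities. If (1) fails, then no group acting cocompactly on $X$ and preserving types has property (T).*

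When the three angles are equal, this is the exact converse of Theorem 1.

Theorem 3 also applies to the complete split Kac–Moody groups over $\mathbb F_q$ whose Weyl group is an $(m_1,m_2,m_3)$ triangle group with $m_i\in\{3,4,6\}$. Here $\cos\alpha_i=2\sqrt q\cos(\pi/m_i)/(q+1)$. The triangle inequalities hold, since the angles lie in $[35^\circ,62^\circ]$ for $q=2$, in $[41^\circ,65^\circ]$ for $q=3$, and in $(45^\circ,90^\circ)$ for $q\ge4$. So **these groups have property (T) if and only if (1) holds**. For type $(4,4,4)$ this means $q\ge7$, and for type $(6,6,6)$ it means $q\ge11$.

### 1.3 Random complexes of bounded average degree

Lubotzky, Luria and Rosenthal [24] introduced unions of random Steiner systems as higher-dimensional random regular graphs. Call a random set of triples of $[n]$ *spread* if, for some constant $C$, it contains any $m$ given triples with probability at most $(C/n)^m$. Spread random Steiner triple systems exist for all large $n\equiv1,3\pmod 6$ [20]. A random relabelling makes them *symmetric*, that is, invariant in law under permutations of $[n]$.

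**Theorem 4.** *Fix $k$. Let $Y$ be the 2-complex formed by the union of $k$ independent, symmetric, spread random Steiner triple systems on $[n]$.*

1. *If $k\le14$, then w.h.p. $\pi_1(Y)$ has the Haagerup property.*
2. *If $k\ge15$, then w.h.p. $\pi_1(Y)$ is infinite and has property (T).*

For the property (T) threshold in Gromov's density model, where degrees are unbounded, see Oppenheim [27].

In $Y(n,c/n;2)$ the homological phase transition occurs at $c\approx2.7538$ [23], and beyond it the fundamental group is not free [26]. Hoffman, Kahle and Paquette [18] proved that this group is a free product of a Kazhdan group and a free group when $np\ge(1+\varepsilon)\log n$. They suggested that a giant Kazhdan factor might be born at the phase transition. Our method gives a proper action on Hilbert space far beyond that point.

**Theorem 5.** *If $np\le10$, then w.h.p. $\pi_1(Y(n,p;2))$ has the Haagerup property.*

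All four results rest on an extension theorem, proved in Section 2: Euclidean metrics on the stars of a complex which satisfy a Markov condition extend to a Hilbertian metric on its universal cover. Sections 3 and 4 construct the local metrics for Theorems 3 and 2. Sections 5 and 6 treat random complexes.

Several ingredients have precedents. On trees, products of projections along geodesics give the Markov products of positive definite kernels studied by Bożejko [6]. Correlated vectors on irregular graphs of large girth appear in Banks and Trevisan [4]. Our summability condition is of Kesten–Stigum type. The asphericity of sparse random complexes, which reappears in Section 5, is due to Costa and Farber [10].

#### Tools: block complexes

A *block complex* is a connected, locally finite simplicial complex in which distinct maximal simplices share at most two vertices. Its *blocks* are the maximal simplices of dimension at least 2. A block is *small* if it is a triangle, and *large* otherwise. Each $L_v$ is an edge-disjoint union of cliques, one for each block at $v$.

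The *girth* of the complex is the least $m\ge2$ for which there are distinct edges $e_1,\dots,e_m$ at a common vertex and distinct blocks $B_1,\dots,B_m$ with $e_i,e_{i+1}\subseteq B_i$ (indices modulo $m$). For a 2-complex this is the least girth of a link.

A simply connected block complex of girth at least 6 is systolic. It is therefore flag, and its graph is bridged [9, 21]. We use three standard properties of the graph distance $d$.

- **(S1)** Two adjacent vertices equidistant from $y$ have a common neighbour closer to $y$.
- **(S2)** The neighbours of a vertex that are closer to $y$ are pairwise adjacent.
- **(S3)** The vertices of any ball can be ordered so that each initial segment spans an isometric subgraph.

Property (S3) holds because balls are convex and finite bridged graphs are dismantlable [1].

**Lemma 1.** *Let $Z$ be a finite connected cell complex whose cells are embedded simplices, and in which distinct maximal cells meet only in vertices and edges. If its girth, defined as above, is at least 6, then its universal cover is a block complex and $\pi_1(Z)$ is torsion-free.*

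*Proof.* Make every cell a regular Euclidean simplex. Each vertex link consists of spherical simplices of side $\pi/3$ glued at vertices, with no closed geodesic shorter than $2\pi$. So the link is CAT(1), and each of these simplices is $\pi$-convex in it. Hence the universal cover is CAT(0) and its cells are convex [7, II.4–II.5]. Two cells meet in a convex union of faces, which is a single face or empty. Finally, a finite group of isometries of a complete CAT(0) space has a fixed point. ∎

## 2 From local to global metrics

In this section $X$ is a simply connected block complex of girth at least 6. Let $W$ be the space of finitely supported complex functions on its vertices with sum zero. For a simplex $\sigma$, let $W_\sigma\subseteq W$ consist of the functions supported on the vertices $x$ for which $\sigma\cup\{x\}$ is a simplex. Thus $W_{uvw}\subseteq W_{uv}\subseteq W_v$ and $W=\sum_vW_v$.

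A *local metric* is a positive semidefinite Hermitian form on each $W_v$, such that the forms of adjacent vertices $u,v$ agree on $W_{uv}$. We specify the form on $W_v$ by giving vectors $f_x$, for $x\in L_v$, which represent $\mathbf 1_x-\mathbf 1_v$. Let $H_\sigma$ be the quotient of $W_\sigma$ by its null vectors. We obtain isometric inclusions $H_{uvw}\subseteq H_{uv}\subseteq H_v$.

The local metric is *Markov* if the following holds in every $H_v$.

> **(M)** For each edge $xz$ of $L_v$, the space $H_{vx}\ominus H_{vxz}$ is orthogonal to $H_{vz}$. It is also orthogonal to $H_{vy}$ whenever $x,z,y$ is an induced path in $L_v$.

Write $P_x$ for the orthogonal projection of $H_v$ onto $H_{vx}$. For $x,z,y$ as above, (M) gives
$$P_xP_z=\text{the projection onto }H_{vxz},\qquad P_xP_y=P_xP_zP_y. \tag{2}$$

**Theorem 6.** *A Markov local metric extends to a positive semidefinite form on $W$, invariant under all automorphisms that preserve the local metric. If the local forms are positive definite and invariant under a cocompact group, then for some $c>0$ and all $x,y$,*
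$$\|\mathbf 1_x-\mathbf 1_y\|^2\ge c\lfloor d(x,y)/3\rfloor .$$

A group preserving the local metric therefore acts by isometries on the affine Hilbert space obtained by completing the space of finitely supported functions with sum 1.

*Proof.* For adjacent $u,v$, let $T_{vu}:H_u\to H_v$ be the projection onto $H_{uv}$ followed by the inclusion. Then $T_{vu}^*=T_{uv}$.

**Claim 1.** *The product $T_{wy}:H_y\to H_w$ of these maps along a geodesic from $y$ to $w$ does not depend on the geodesic.*

We use induction on $d(y,w)$. Suppose two geodesics enter $w$ through different vertices $v,v'$. These are adjacent by (S2), and by (S1) they have a common neighbour $u$ closer to $y$. It suffices to show that $T_{wv}T_{vu}=T_{wv'}T_{v'u}$.

The path $u,v',w$ is induced in $L_v$. By (2), $T_{wv}T_{vu}$ first projects $H_u$ onto $H_{uvv'}$, and then projects onto $H_{vv'w}$ inside $H_{vv'}$. This description is symmetric in $v$ and $v'$, which proves the claim. Reversing a geodesic gives $T_{wy}^*=T_{yw}$.

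**Claim 2.** *For each $y$ there is a linear map $\pi_y:W\to H_y$ which induces $T_{yv}$ on every $H_v$.*

We first show that $T_{yu}h=T_{yv}h$ for $h\in H_{uv}$. If $u$ is closer to $y$ than $v$, then $T_{yv}h=T_{yu}T_{uv}h=T_{yu}h$. If they are equidistant from $y$, take a common neighbour $z$ closer to $y$. By (2), both $T_{zu}h$ and $T_{zv}h$ equal the projection of $h$ onto $H_{uvz}$. Applying $T_{yz}$ gives the assertion.

Now assign to each oriented edge $uv$ the vector $T_{yu}(\mathbf 1_v-\mathbf 1_u)=T_{yv}(\mathbf 1_v-\mathbf 1_u)$. These vectors sum to zero around a triangle $uvw$, because $T_{yu},T_{yv},T_{yw}$ agree on $H_{uvw}$. As $X$ is simply connected, they sum to zero around every closed walk. Hence they define $\pi_y$.

*The form.* For $a=\sum a_x$ and $b=\sum b_y$ with $a_x\in W_x$ and $b_y\in W_y$, put
$$\langle a,b\rangle=\sum_{x,y}\langle a_x,T_{xy}b_y\rangle=\sum_x\langle a_x,\pi_xb\rangle=\sum_y\langle\pi_ya,b_y\rangle .$$
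The last two expressions show that this does not depend on the decompositions. The form is Hermitian and invariant, and it extends the local forms.

*Positivity.* Order a ball as $v_1,v_2,\dots$ using (S3), and let $W^j=\sum_{i\le j}W_{v_i}$. Let $M$ be the sum of the spaces $W_{uv_j}$ over the earlier neighbours $u$ of $v_j$. Let $N$ be its orthogonal complement in $W_{v_j}$. Since $M\subseteq W^{j-1}$, we have $W^j=W^{j-1}+N$.

For $i<j$, some geodesic from $v_i$ enters $v_j$ through an earlier neighbour. So the range of $T_{v_jv_i}$ lies in the image of $M$, and therefore $N\perp W^{j-1}$. By induction the form is positive semidefinite, and it is positive definite if the local forms are.

*Growth.* Assume the local forms are positive definite, so that $\pi_y$ is the orthogonal projection onto $W_y$. Let $x=x_0,x_1,\dots,x_m$ be every third vertex of a geodesic from $x$ to $y$. Let $r_i$ be the component of $\mathbf 1_{x_i}-\mathbf 1_{x_{i-1}}$ orthogonal to $W_{x_{i-1}}+W_{x_i}$. The closed neighbourhoods of $x_{i-1}$ and $x_i$ are disjoint, so $r_i\ne0$. By cocompactness, $\|r_i\|^2\ge c>0$.

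The vector $r_i$ lies in the sum of the spaces $W_z$ with $z$ on the segment from $x_{i-1}$ to $x_i$. If $w$ lies on the geodesic at or after $x_i$, then $\pi_wr_i=T_{wx_i}\pi_{x_i}r_i=0$. Similarly $\pi_wr_i=0$ at or before $x_{i-1}$. Thus the $r_i$ are pairwise orthogonal and $\langle\mathbf 1_y-\mathbf 1_x,r_i\rangle=\|r_i\|^2$. Bessel's inequality completes the proof. ∎

## 3 Distance-regular links

*Proof of Theorem 3.* With the angle as distance, the complex lines in $\mathbb C^2$ form a round sphere of radius $1/2$. The $\alpha_i$ lie in $(0,\pi/2)$, satisfy the triangle inequalities and have sum at most $\pi$. So they are the pairwise angles of three distinct lines. These lines contain non-zero vectors with sum zero. Hence there are $p_1,p_2,p_3\in\mathbb C^2$ with
$$|\langle p_j-p_i,p_l-p_i\rangle|=\cos\alpha_i\,\|p_j-p_i\|\,\|p_l-p_i\|\qquad(\{i,j,l\}=\{1,2,3\}).$$

All links have the same degree $k$. Fix $v$ of type $i$ and put $\lambda=\cos\alpha_i$. For $x\in L_v$, let $u_x$ be the normalised projection of $\mathbf 1_x$ onto the $\lambda$-eigenspace of $L_v$. By distance-regularity, $\langle u_x,u_y\rangle$ depends only on the distance between $x$ and $y$ in $L_v$. Also
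$$\sum_{y\sim x}u_y=k\lambda u_x, \tag{3}$$
so neighbours have inner product $\lambda$.

Choose $c_j,c_l\in\mathbb C$ with $|c_j|=\|p_j-p_i\|$, $|c_l|=\|p_l-p_i\|$ and $c_j\overline{c_l}\lambda=\langle p_j-p_i,p_l-p_i\rangle$. Set $f_x=c_{\mathrm{type}(x)}u_x$. Every triangle then carries the Hermitian form of $p_1p_2p_3$.

*The forms agree.* For a triangle $vxy$, let $n_y\in W_{vxy}$ be the function that is orthogonal to $\mathbf 1_x-\mathbf 1_v$ and equals 1 at $y$. It and its norm are determined by the triangle. In $H_v$ it is represented by $c_{\mathrm{type}(y)}(u_y-\lambda u_x)$. These $k$ vectors sum to zero by (3), and their pairwise inner products are equal. So $\langle n_y,n_{y'}\rangle=-\|n_y\|^2/(k-1)$ for $y\ne y'$. The same value is obtained in $H_x$.

*Condition (M).* Let $D$ be spanned by the differences $u_{x'}-u_{x''}$, where $x',x''$ are neighbours of $x$ other than $z$. By (3), $H_{vx}=H_{vxz}+D$. Every such $x'$ is at distance 1 from $x$, 2 from $z$, and 3 from any other neighbour $y$ of $z$. Its distance from any neighbour of $y$ other than $z$ is 4 if the girth is at least 8, and 2 in a projective plane. These distances do not depend on $x'$. So $D$ is orthogonal to $H_{vz}$ and to $H_{vy}$, which gives (M).

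Theorem 6 now gives an isometric action. It is continuous, because finitely supported functions have open stabilisers. Since $\lambda\ne\pm1$, the $u_x$ sum to zero over each side of the bipartite graph $L_v$, so $\sum_xf_x=0$.

Suppose the group fixed a point $o$. Then $v\mapsto\|\mathbf 1_v-o\|^2$ would take finitely many values. But $\sum_xf_x=0$ makes each value strictly smaller than the average over the neighbours, a contradiction. ∎

## 4 Links of large girth

Put $\zeta=2-\sqrt3$ and $s_0=\zeta^2=7-4\sqrt3$. The number 14 comes from the inequalities $13s_0<1<14s_0$.

A *weighting* of a block complex assigns to each edge $e$ a number $s_e\in[0,s_0]$ with $s_e(k_e-1)\le0.999$, where $k_e$ is the number of small blocks containing $e$.

A walk in $L_v$ is *reduced* if consecutive steps lie in different cliques. For a reduced walk $\gamma=(x_0,\dots,x_r)$, define $K(\gamma)=K_r$ by
$$K_0=1,\qquad K_1=\tfrac12,\qquad K_{i+1}=\tfrac12K_i-t_i\left(K_{i-1}-\tfrac12K_i\right). \tag{4}$$
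Here $t_i=s_{vx_i}$ if both steps at $x_i$ come from small blocks, and $t_i=0$ otherwise.

**Lemma 2.** *We have $0<K(\gamma)\le2^{-r}$, and $K(\gamma)$ is non-increasing in each $t_i\in[0,s_0]$. For a reduced concatenation, $K(\gamma\gamma')\le K(\gamma)K(\gamma')$. If every $t_i$ equals $s_0$, then $K(\gamma)=(1+r\sqrt3/2)\zeta^r$.*

*Proof.* The ratios $\rho_i=K_i/K_{i-1}$ satisfy $\rho_1=1/2$ and $\rho_{i+1}=\frac12-t_i(1/\rho_i-\frac12)$. Since $\zeta^2-4\zeta+1=0$, this recursion preserves $[\zeta,1/2]$. It is non-decreasing in $\rho_i$ and non-increasing in $t_i$. Setting $t_i=0$ at a junction turns $K(\gamma\gamma')$ into $K(\gamma)K(\gamma')$. When all $t_i=s_0$, the characteristic polynomial of (4) has the double root $\zeta$. ∎

Let $L$ be a component of a link. Let $\tilde L$ be the graph of its universal cover, where cliques are regarded as simplices. Then $\tilde L$ is a tree of cliques, and its geodesics are its reduced walks. Write $K(x,y)$ for the value of $K$ on the geodesic from $x$ to $y$. Given $\Delta\ge2$, call a vertex of $\tilde L$ *quiet* if all vertices within distance 8 of it have degree at most $\Delta$.

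**Theorem 7.** *For every $\Delta$ there is $m=m(\Delta)$ such that the following holds. Let $\Gamma$ act properly and cocompactly, preserving a weighting, on a simply connected block complex of girth greater than $2R+8$. Suppose that in every $\tilde L$:*

*(a) $\sum_yK(x,y)^2<\infty$ for every $x$;*

*(b) every geodesic with $R$ vertices contains at least $m$ quiet vertices.*

*Then $\Gamma$ has the Haagerup property.*

*Proof.* We first realise $K$ by vectors on $\tilde L$, and then transfer its short-range values to $L$.

For $x\in\tilde L$, let $E_x$ be the real inner product space with basis $f_x$ and $f_y$ ($y\sim x$), defined as follows. The vector $f_x$ has norm 1. The vectors $n_y=f_y-f_x/2$ are orthogonal to $f_x$ and have squared norm $3/4$. For $y\ne y'$,
$$\langle n_y,n_{y'}\rangle=\begin{cases}1/4&\text{if }y\sim y',\\ -3s_{vx}/4&\text{if }xy\text{ and }xy'\text{ come from small blocks},\\ 0&\text{otherwise.}\end{cases} \tag{5}$$
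This is positive definite because $s_e(k_e-1)<1$. On each clique $Q$, the vectors $f_y$ are unit vectors with pairwise inner product $1/2$. So their span $E_Q$ carries the same inner product in every $E_x$ with $x\in Q$.

The incidence graph of vertices and cliques is a tree. Glue the spaces $E_x$ along the spaces $E_Q$ following this tree, each time taking the new orthogonal complement to be orthogonal to everything present. We obtain linearly independent vectors $f_x$ with the following property.

> $(*)$ For each clique $Q$, the spans of the different branches of the tree at $Q$ are orthogonal modulo $E_Q$.

Along a geodesic, let $Q$ be the clique containing $x_{i-1}$ and $x_i$. The projection of $f_{x_{i+1}}$ onto $E_Q$ is $\frac12f_{x_i}-t_i(f_{x_{i-1}}-\frac12f_{x_i})$. By $(*)$ and (4), $\langle f_x,f_y\rangle=K(x,y)$.

Let $G$ be the set of vertices within distance 4 of a quiet vertex, and let $I_G$ be the diagonal matrix of its indicator. Inequalities between kernels refer to quadratic forms on finitely supported functions.

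**Claim 3.** *$K\ge\theta I_G+\theta'I$ for some $\theta,\theta'>0$, where $\theta$ depends only on $\Delta$.*

Let $B(y)$ be the ball of radius 2 about $y$. In the span of its vectors, take $f_y^*$ with $\langle f_y^*,f_w\rangle=\mathbf 1_{y=w}$ for $w\in B(y)$. This identity extends to $w\notin B(y)$: apply $(*)$ to the clique containing the second step from $y$ towards $w$. Hence $\langle f_y^*,f_{y'}^*\rangle=0$ when $d(y,y')>2$.

For $y\in G$, the ball $B(y)$ has boundedly many possible shapes and its weights range over a compact set. So $\|f_y^*\|$ is bounded in terms of $\Delta$, and so is the norm of the Gram matrix of $(f_y^*)_{y\in G}$. For $a=\sum a_yf_y$ we get
$$\sum_{y\in G}a_y^2=\sum_{y\in G}\langle a,f_y^*\rangle^2\le\frac{\|a\|^2}{2\theta}.$$
The same argument, with the maximum degree of $L$ in place of $\Delta$, gives $K\ge2\theta'I$. Averaging the two bounds proves the claim.

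As the girth exceeds 8, $K(x,y)$ is well defined for $x,y\in L$ at distance at most 4.

**Claim 4.** *Some positive definite matrix on $L$ agrees with $K$ on all pairs at distance at most 4.*

Suppose not, and separate the affine space of real symmetric matrices with these entries from the open positive definite cone. We obtain a positive semidefinite $M\ne0$, supported on pairs at distance at most 4, with
$$\sum_{x,y\in L}M_{xy}K(x,y)\le0. \tag{6}$$
Lift $M$ to a kernel $\tilde M$ supported on pairs at distance at most 4 in $\tilde L$. By the girth assumption, its restriction to any set of diameter at most $2R$ is a principal submatrix of $M$.

We now cut $\tilde L$ at random. Fix a root, and let $h(x)$ count the quiet vertices on the geodesic from the root to $x$. Choose $j\in\mathbb Z/m$ uniformly, and *mark* the quiet vertices with $h\equiv j$. Partition the vertices according to the last marked vertex, if any, on their geodesic from the root. By (b), each part has diameter at most $2R$. So deleting the entries of $\tilde M$ between different parts leaves a positive semidefinite kernel.

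Two vertices at distance at most 4 are separated only if the geodesic between them contains a marked vertex. This has probability at most $5/m$, and it requires both to lie in $G$. Take expectations and use $|M_{xy}|\le\sqrt{M_{xx}M_{yy}}$. We find that
$$A:=\tilde M+\varepsilon D\ge0,\qquad\text{where }\varepsilon=5\Delta^5/m,\quad D=\operatorname{diag}(\tilde M_{yy})\,I_G .$$
Choose $m$ so that $\varepsilon\le\theta$.

Put $K'=K-\theta I_G-\theta'I\ge0$. Both $A$ and $K'$ are invariant under the deck group, which acts freely. Let $F$ be a fundamental set of vertices. We pair $A$ with $K'$, following the idea of Godement's theorem on square-summable positive definite functions. If $B$ is a real polynomial in $A$, then summing over orbits of triples gives
$$\sum_{x\in F}\sum_y(B^2)_{xy}K'_{xy}=\sum_{z\in F}\sum_{x,y}B_{zx}B_{zy}K'_{xy}\ge0 .$$
Since $A$ is a bounded positive operator on $\ell^2(\tilde L)$, we can let $B^2\to A$ in norm. The rows of $K'$ lie in $\ell^2$ by (a), so
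$$0\le\sum_{x\in F}\sum_yA_{xy}K'_{xy}\le\sum_{x,y\in L}M_{xy}K(x,y)-\theta'\operatorname{tr}M-(\theta-\varepsilon)\sum_{x\in F}D_{xx}.$$
This contradicts (6) and proves the claim.

Use the matrices of Claim 4 as Gram matrices on the links, with different components orthogonal. We may choose them $\Gamma$-equivariantly, by averaging over the stabiliser of one vertex in each orbit.

The vector $n_y$ represents $\mathbf 1_y-\frac12(\mathbf 1_v+\mathbf 1_x)$, and (5) is symmetric in $v$ and $x$. So the forms agree on $W_{vx}$. Condition (M) holds in $\tilde L$ by $(*)$. It involves only pairs at distance at most 4, so it holds in $L$ too. Theorem 6 now gives a proper action. ∎

*Proof of Theorem 2.* Take $s_e=s_0$, $\Delta=14$ and $R=m(14)$. Every vertex is quiet. By Lemma 2, the sum in (a) is at most $1+14\sum_{r\ge1}13^{r-1}(1+r)^2s_0^r<\infty$. So Theorem 7 applies with $g_0=2R+9$.

For sharpness, take three vertices and join the three pairs by edges $a_x$, $b_x$ and $c_x$ respectively, for $x\in[N]$. Attach the triangles $a_xb_{\sigma_i(x)}c_{\tau_i(x)}$ for $i\le15$, where $\sigma_i,\tau_i$ are independent uniform permutations.

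Each link is a random lift of the graph with two vertices and 15 parallel edges. With probability tending to 1, its non-trivial adjacency eigenvalues have modulus at most $2\sqrt{14}+o(1)<15/2$ [5]. The edge–triangle incidence graph is a random lift of $K_{3,15}$. Its numbers of short cycles are asymptotically independent Poisson variables [17], so its girth exceeds any given constant with probability bounded away from 0.

For large $N$ both events occur. By Lemma 1 and Theorem 1, the fundamental group has property (T). It is infinite, because it is torsion-free and the complex is aspherical with Euler characteristic $3+12N$. ∎

## 5 Random Steiner complexes

The links of a random complex contain some short cycles. We remove them by filling them with simplices.

A set $S$ of triangles is *tightly connected* if it is connected through shared edges. We also regard $S$ as a complex.

**Lemma 3.** *For a spread random 2-complex there is $\eta\in(0,1/20)$ such that, with $g=\lfloor\eta\log n\rfloor$, w.h.p. every tightly connected set $S$ of at most $20g$ triangles spans at least $|S|$ vertices.*

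*Proof.* Otherwise some tightly connected set has $f\le20g$ triangles and exactly $f-1$ vertices. Build it along a spanning tree, attaching one triangle at a time along an edge. Exactly three steps add no new vertex. So there are at most $12^ff^6n^{f-1}$ such sets, and each is present with probability at most $(C/n)^f$. The sum over $f$ is $o(1)$ for small $\eta$. ∎

**Lemma 4.** *Let $Y$ be a connected 2-complex satisfying the conclusion of Lemma 3. Then there is a complex $Y^*$ as in Lemma 1, of girth greater than $g$, with $\pi_1(Y^*)=\pi_1(Y)$ and the following properties.*

1. *Its small blocks are triangles of $Y$.*
2. *Each large block is a simplex attached along a subcomplex of $Y$ with the same vertices. This subcomplex has at most $2g$ triangles and connected vertex links.*
3. *Distinct large blocks share no edge. A family of at most $g$ blocks, connected through shared edges, contains at most two large ones.*

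*Proof.* For tightly connected $S$, let $r(S)$ be the cycle rank of its edge–triangle incidence graph, and let $b_i$ denote Betti numbers modulo 2. If $S$ has $f\le20g$ triangles, $e$ edges and $w$ vertices, then $r(S)=2f-e+1$. Euler's formula gives
$$r(S)+b_1(S)-b_2(S)=f-w+2\le2 .$$
A minimal 2-cycle is tightly connected, with $b_2=1$ and $2e\le3f$. So if $f\le20g$, then $f\le4$ and the cycle is the boundary of a tetrahedron. Delete faces of such boundaries one at a time until none is left. This preserves $\pi_1$, and afterwards
$$r(S)+b_1(S)\le2\qquad\text{whenever }|S|\le20g. \tag{7}$$

A *wheel* is the cone over a cycle in a link. It gives a cycle in the incidence graph passing through all its triangles. A *double wheel* is a union of two different wheels with a common edge, having at most $2g$ triangles in total.

By (7), a double wheel $D$ has $r(D)=2$ and $b_1(D)=0$. So its two wheels have connected intersection, and $D$ is simply connected by van Kampen's theorem. Its vertex links are connected, since a disconnected link in a tightly connected complex forces $b_1>0$. Also by (7), any wheel with at most $10g$ triangles that shares an edge with $D$ lies in $D$.

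Define the *large pieces* to be the double wheels, together with the wheels of at most $g$ triangles that lie in no double wheel. By the above, distinct large pieces share no edge. Form $Y^*$ by attaching, along each large piece, a new full simplex on its vertex set. The pieces are simply connected, so $\pi_1$ is unchanged.

If a connected family of at most $g$ blocks contained three large ones, some connected subfamily would contain exactly three. It would have at most $7g$ triangles of $Y$ and $r\ge3$, contrary to (7). This proves part 3.

Suppose finally that blocks $B_1,\dots,B_m$ at a vertex $v$ witness girth $m\le g$. At least one of them is a small block $t$. Join consecutive edges at $v$ by paths in the links of the pieces. This gives a closed trail in the link of $v$ in $Y$, and hence a wheel $A$ containing $t$, with at most $5g$ triangles. There are three cases.

- If $A$ uses no triangle of a large piece, then $|A|\le g$, so $t$ lies in a large piece.
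- If $A$ uses triangles of a double wheel, or of two large pieces, then its union with them has $r\ge3$.
- If $A$ uses triangles of just one large piece, a wheel $A'$, then $A\cup A'$ is a double wheel containing $t$.

Each case is a contradiction. ∎

Put $s(q)=\min\{s_0,0.999/q\}$, with $s(0)=s_0$. Note that $s(q)=s_0$ for $q\le13$.

**Lemma 5.** *Let $Y^+$ be a 2-complex on $[n]$ satisfying the conclusion of Lemma 3. Give each edge of degree $q+1\ge1$ the weight $s(q)$. Suppose there are constants $\kappa<1$ and $\Delta$ such that, in every link of $Y^+$:*

*(i) for every $x$ and $r\le g$, the sum of $K(\gamma)^2$ over the paths of length $r$ from $x$ is at most $\kappa^r\log^4n$;*

*(ii) every connected subgraph with at most $5g$ edges contains at most $g/1000$ vertices whose degree in the link exceeds $\Delta$.*

*Then, for large $n$, $\pi_1(Y)$ has the Haagerup property for every connected subcomplex $Y\subseteq Y^+$.*

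*Proof.* Keep these weights on $Y^*$, and give all other edges weight 0. We apply Theorem 7 to the universal cover of $Y^*$, with $R=\lfloor g/3\rfloor$.

A reduced walk of length $g$ in a link of $Y^*$ is a path, and at most two of its steps come from large blocks. Each such step has at most $g$ possible positions and at most $3g$ possible endpoints. By (i) and Lemma 2, the sum of $K(\gamma)^2$ over these walks from a given vertex is
$$O\left(g^4\kappa^{g}\log^{12}n\right)\le1/2 .$$
Submultiplicativity now gives (a).

For (b), suppose that a geodesic with $R$ vertices has fewer than $R/2$ quiet ones. Choose $t=\lfloor R/40\rfloor$ non-quiet vertices on it, at pairwise distance at least 20. Join each, by a path of length at most 8, to a vertex of degree greater than $\Delta$. These $t$ endpoints are distinct and non-adjacent, and they remain so in $L$ by the girth bound.

Take the blocks used by the geodesic and by these paths, together with any large blocks at the endpoints. They form a connected family of at most $g$ blocks, so at most two are large. Hence at least $t-2$ endpoints have degree greater than $\Delta$ in the link of $Y^+$. They lie in a connected subgraph of that link with at most $5g$ edges, contrary to (ii). So there are at least $R/2\ge m(\Delta)$ quiet vertices. ∎

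*Proof of Theorem 4.* The complex $Y$ is spread. If $k\le14$, then (ii) holds with $\Delta=14$, and (i) holds with $\kappa=13s_0$ by Lemma 2. Lemma 5 gives part 1.

Now let $k\ge15$, and count triangles with multiplicity. By symmetry, each link is a union of $k$ independent uniform perfect matchings. By Friedman's theorem [15, Theorem 1.3], for fixed $\varepsilon>0$ its second adjacency eigenvalue is at most $2\sqrt{k-1}+\varepsilon$ with probability $1-O(n^{-2})$. Since $2\sqrt{k-1}<k/2$, the union bound and Theorem 1 give property (T).

Only $O(n^2g^2)$ triples lie in blocks of $Y^*$. So $Y^*$ has a 3-cycle that spans no simplex, whereas its universal cover is flag. Thus $\pi_1(Y)$ is non-trivial, and it is infinite by Lemma 1. ∎

## 6 The Linial–Meshulam complex

*Proof of Theorem 5.* Couple $Y(n,p;2)$ as a subcomplex of $Y^+=Y(n,10/n;2)$, which is spread. We check that the hypotheses of Lemma 5 hold w.h.p.

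*Condition (ii).* The expected number of trees with $j\le5g+1$ vertices in all the links is at most $n^2(10e)^j$. There are at most $2^j$ ways to choose $t=\lceil g/1000\rceil$ vertices of such a tree. If these all have degree greater than $\Delta$, and $\Delta$ is large, then at least $\Delta t/3$ edges outside the tree meet them. This has conditional probability at most $(30e/\Delta)^{\Delta t/3}$. As $t=\Theta(\log n)$, the union bound gives (ii) for a large constant $\Delta$.

*Condition (i) on a tree.* Consider a Galton–Watson tree with offspring distribution $q\sim\mathrm{Bin}(n,10/n)$, in which a vertex with $q$ children has weight $s(q)$. To a downward path of length $i$ attach the pair $(a,b)=(K_i,\,K_{i-1}-K_i/2)$, with $(a,b)=(1,0)$ when $i=0$. By Lemma 2, $0\le a,b\le2^{1-i}$. By (4), each one-step extension has the pair
$$a'=\tfrac12a-s(q)b,\qquad b'=\tfrac34a+\tfrac12s(q)b .$$
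Define the positive definite form
$$\Phi(a,b)=a^2-0.4955\,ab+0.063\,b^2,$$
and put $\mu_j=\mathbb E[q\,s(q)^j]$. Expanding gives
$$\mathbb E[q\,\Phi(a',b')]=0.099625\,\mu_0\,a^2-0.705\,\mu_1\,ab+1.2635\,\mu_2\,b^2. \tag{8}$$

Here $\mu_0=10$. For a Poisson variable $q$ of mean 10,
$$\mathbb P(q\le12)=0.79155\ldots,\qquad\mathbb P(q\ge14)=0.13553\ldots,\qquad\mathbb E[q^{-1};\,q\ge14]=0.008898\ldots$$
Therefore, as $n\to\infty$,
$$\mu_1\to10s_0\,\mathbb P(q\le12)+0.999\,\mathbb P(q\ge14)>0.7036,$$
$$\mu_2\to10s_0^2\,\mathbb P(q\le12)+0.999^2\,\mathbb E[q^{-1};\,q\ge14]<0.0497 .$$
For large $n$, the three coefficients in (8) are thus at most $0.99625$, $-0.496$ and $0.0628$. Each is strictly smaller than the corresponding coefficient of $\Phi$. Hence (8) is at most $\kappa_0\Phi(a,b)$ for all $a,b\ge0$, with a constant $\kappa_0<1$.

Fix $\kappa$ with $\max\{\kappa_0,1/4\}<\kappa<1$. Let $S_i$ be the sum of $\Phi$ over the paths of length $i$ from the root. With probability $1-n^{-\omega(1)}$, no vertex within depth $g$ has more than $\log n$ children. Given the first $i$ generations, $S_{i+1}$ is a sum of independent terms, and after this truncation each is $O(4^{-i}\log n)$. The Chernoff bound gives
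$$S_{i+1}\le\kappa S_i+O(4^{-i}\log^2n)$$
except with probability $n^{-10}$. It follows that
$$\sum_{|\gamma|=r}K(\gamma)^2=O(\kappa^r\log^2n)\qquad\text{for all }r\le g. \tag{9}$$
The expected number of vertices within depth $g$ is at most $n$. So with probability $1-o(n^{-2})$, (9) holds for the downward paths from every such vertex.

*Condition (i) in a link.* Fix $v$ and $x$. Couple the breadth-first search tree of the ball of radius $g$ about $x$ in $L_v$ as a subtree of the Galton–Watson tree. By the union bound, we may assume (9) for all $v$ and $x$.

The ball has at most two non-tree edges. Indeed, three such edges together with their paths to $x$ would form a graph whose cone violates Lemma 3. Let $J$ consist of $x$, the non-tree edges and their paths to $x$, so that $J$ has at most $4g+1$ vertices. A path from $x$ inside $J$ is determined by its endpoint and the non-tree edges it uses. Hence there are $O(g)$ such paths.

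Any path of length $r\le g$ from $x$ stays in $J$ for some number $j$ of steps, and then descends the tree. By Lemma 2, the first part contributes a factor of at most $4^{-j}\le\kappa^j$ to $K^2$. The interior vertices of the second part meet no non-tree edge. Since $s$ is non-increasing, Lemma 2 bounds $K$ on this part by its value in the Galton–Watson tree.

By (9), the total is $O(g\kappa^r\log^2n)\le\kappa^r\log^4n$. This is (i), and Lemma 5 completes the proof. ∎

## 7 Conclusions

We have shown that Garland's method locates the onset of property (T) exactly in three settings: complexes whose links have large girth, complexes with distance-regular links as in Theorem 3, and random Steiner complexes. In the first and third, every degree below the threshold gives the Haagerup property.

Two questions about random complexes remain open. First, we do not claim that the constant 10 in Theorem 5 is optimal. Our local metrics make every triangle equilateral, and the sharp constant for $Y(n,p;2)$ may require edge lengths that depend on the local degrees.

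Second, Theorem 4(1) uses the spread assumption. The uniform distribution on Steiner triple systems is conjectured to be spread (see [11]), and Theorem 4 would then apply to it unchanged.
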